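# Harebell: A Characterization of Private Multi-party Computation

Claude

*Autonomous unpublished manuscript*

## Abstract

We present Harebell, a calculus that decides which finite deterministic functions can be computed with perfect privacy against semi-honest coalitions. It applies to any number of parties and any family of coalitions. The answer has been known since the late 1980s for an honest majority and for two parties. For three or more parties without an honest majority, only special cases were understood.

Harebell conditions on the messages that cross a cut, which yields a few closure rules. Our main result is that these rules are the only obstruction: whatever they do not forbid, a finite, perfectly correct protocol achieves. As consequences, the known necessary condition for functions with a single receiver is also sufficient, and every function has a "best possible" protocol in the sense of Halevi, Ishai, Kushilevitz and Rabin.

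## 1 Introduction

Several parties hold private inputs and communicate over private channels. They want to compute a function so that no coalition learns more than its own inputs and outputs reveal. The parties follow the protocol, but have unbounded computing power. For which functions is this possible?

When coalitions are strict minorities, it is possible for every function [8, 10]. For two parties, Kushilevitz [20] and Beaver [5] gave a combinatorial characterization. Chor and Kushilevitz [12] settled Boolean functions for any number of parties. To our knowledge the general question has remained open since then, even for three parties. Agarwal, Anand and Prabhakaran [1] describe it as a fundamental problem of the area.

The usual tool for proving impossibility is the *partition argument*: merge the parties into two groups and apply the two-party theory. Chor and Ishai [11] showed that this tool is incomplete. For an example of that phenomenon, let three parties hold one bit each, and let all of them learn which of the following five sets contains $(x_1,x_2,x_3)$:

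$$
A=\{010,011\},\quad B=\{001,101\},\quad C=\{100,110\},\quad \{000\},\quad \{111\}.
$$

Call this function SPIRAL. It is privately computable once parties 2 and 3 are merged. They announce whether the output is $B$. If it is not, party 1 announces its bit and they announce the output. The transcript is a function of the output, so nothing else leaks. The other two partitions are symmetric. Yet SPIRAL has no three-party protocol that is private against all coalitions.

A characterization must therefore follow all partitions at once, and explain when the information flows across them can come from a single protocol.

Our treatment of partitions has a parallel in the program logic Bluebell of Bao, D'Osualdo and Farzan [2]. Its *joint conditioning* modality expresses a relation between distributions by decomposing them as mixtures with the same weights. Independence can then be exploited inside each component. Bluebell uses this to verify given programs, among them a protocol for secure addition. We determine which protocols exist. Our contributions are the following.

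- **A characterization.** A function has a perfectly private protocol exactly when a certain fixed point of closure rules determines its outputs. The condition is decidable in time polynomial in $2^n$ and the size of the function table (Theorem 4.5).
- **A realization theorem.** Every one-way flow of information that is consistent with the rules is produced exactly by a protocol (Theorem 4.4). This is the main technical step.
- **Two applications.** We close the gap left in [1] for functions with a single receiver, and we extend the guarantee of [14] to all functions (Section 5).

The general characterization concerns perfect privacy. It extends to statistical privacy with error $\delta$ for protocols with $o(\log(1/\delta))$ messages, and to any number of messages when there is a single receiver. We do not settle the remaining statistical case. Our protocols establish feasibility and are very inefficient. Complete proofs are in the appendices.

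## 2 A Tour of Harebell

### 2.1 Privacy as Joint Conditioning

Split the parties into a set $S$ and its complement $\bar S$. For inputs $x,y$ that agree outside $S$, write $x\approx_S y$ to say that the view of $\bar S$ has the same distribution on both.

Let $\tau$ be the sequence of messages exchanged between the two sides. Conditioned on $\tau$, the sides are independent, so a run on input $x$ has distribution

$$
\sum_\tau \mu_x(\tau)\;\kappa_S(\tau,x_S)\otimes\kappa_{\bar S}(\tau,x_{\bar S}).
$$

The statement $x\approx_S y$ says precisely that $\mu_x=\mu_y$. It is thus a joint conditioning: two runs are mixtures with the same weights, and their components differ only in the factor belonging to $S$.

The factorization across the cut gives a frame rule. A change that $S$ can hide from $\bar S$ remains hidden after any change that $\bar S$ can hide from $S$. Two simpler observations complete the picture. A smaller coalition sees less than a larger one, and a message to party $j$ teaches nothing to a coalition that excludes $j$.

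### 2.2 The Laws at Work

Consider SPIRAL, and suppose that so far no coalition has learned anything. Let the next message go to party 1.

Privacy requires $010\approx_{\{3\}}011$, since both inputs give output $A$. The message does not reach party 3, so party 3 still cannot distinguish any two values of $(x_1,x_2)$. The frame rule therefore carries the requirement from $(x_1,x_2)=(0,1)$ to every value of that pair. Hence parties 1 and 2 together still know nothing about $x_3$.

The set $C$ shows in the same way that parties 1 and 3 know nothing about $x_2$. Changing the two bits one at a time, we find that party 1 knows nothing about $(x_2,x_3)$. The message was therefore uninformative. The other receivers are symmetric, so no protocol ever makes progress.

> Harebell repeats this calculation. For each receiver it finds the least indistinguishability that must survive one more message, and it continues until nothing changes.

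### 2.3 From Derivations to Protocols

The difficult direction is to show that everything else can be revealed. There are three ingredients.

1. **Conditioning removes context.** Whether $S$ may hide a change can depend on the inputs of $\bar S$. After conditioning on the messages already exchanged, it depends only on the joint view of $S$.
2. **Hidden changes become linear maps.** We encode the views as a sum of vectors, one for each sender. The changes hidden by $S$ form a group $G_S$ of linear maps, and the groups of disjoint sets commute. The receiver gets the sum multiplied by a random group element $g$.
3. **The senders sample $g$ together.** For every $S$, the senders outside $S$ must learn exactly the coset $gG_S$.

> The sampling task is itself a sequence of information flows obeying the same rules. It does not involve the receiver, so it is solved by induction on the number of parties.

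## 3 Preliminaries: Protocols and Cuts

Let $N=\{1,\dots,n\}$ with $n\ge2$, and let $X=\prod_iX_i$, where each $X_i$ is finite and nonempty. A party without an input has $|X_i|=1$. Party $i$ is to learn $f_i(x)$. We write $X_S=\prod_{i\in S}X_i$, and $x_S$ for the restriction of $x$ to $S$. A *cut* is a nonempty proper subset $S\subset N$.

**Definition 3.1 (Protocols).** Each party has an independent random tape. A *protocol* is a fixed, finite or infinite, sequence of steps. Each step names a sender and a receiver, and the sender computes a message from a countable set as a function of its view.

The *view* of a party consists of its input, its tape and the messages it has received. The view of a coalition is the tuple of its members' views. Outputs are functions of the final views.

A protocol is *finite* if it has finitely many steps and every tape is uniform on a finite set. An *execution* of a finite protocol is a tuple of $n$ views that has positive probability on some input.

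Synchronous protocols, with or without broadcast, fit this definition. One lists the messages of each round in turn and represents silence by a blank message. The *transcript* across a cut $S$ is the sequence of messages between $S$ and $\bar S$.

**Definition 3.2 (Privacy and error).** Fix a family $\mathcal A$ of coalitions. A protocol is *$\delta$-private* if the following holds for all $T\in\mathcal A$: whenever $x_T=y_T$ and $f_i(x)=f_i(y)$ for all $i\in T$, the views of $T$ on $x$ and $y$ are within total variation distance $\delta$. *Private* means $0$-private.

The *error* of a protocol is the largest probability, over parties $i$ and inputs $x$, that party $i$ fails to output $f_i(x)$.

## 4 The Harebell Calculus

### 4.1 Facts and Systems

A *fact* is a formal statement $x\approx_S y$, where $S$ is a cut and $x_{\bar S}=y_{\bar S}$.

**Definition 4.1 (Systems).** A *system* is a set of facts in which each $\approx_S$ is an equivalence relation on $X$, and which is closed under the following rules, where $S,S'$ are cuts:

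$$
\frac{x\approx_S y\qquad S\subseteq S'}{x\approx_{S'}y}\ \text{(widen)}
\qquad\qquad
\frac{x\approx_S y\qquad x\approx_{\bar S}z}{z\approx_S(y_S,z_{\bar S})}\ \text{(frame)}
$$

The set $\top$ of all facts is a system. Every set of facts generates a least system, which consists of the facts derivable by reflexivity, symmetry, transitivity, widen and frame.

**Definition 4.2 (Refinement and realization).** A system $\sigma'$ is a *$j$-refinement* of a system $\sigma$ if $\sigma'\subseteq\sigma$ and the two agree on all cuts that contain $j$.

A finite protocol *realizes* $\sigma$ if, for every fact $x\approx_Sy$, the views of $\bar S$ on $x$ and $y$

- have the same distribution when the fact is in $\sigma$, and
- have disjoint supports when it is not.

In a realizing protocol, the view of $\bar S$ determines the $\approx_S$-class of the input. The empty protocol realizes $\top$.

### 4.2 The Characterization

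Let $R$ be the set of facts required by privacy: those $x\approx_Sy$ with $\bar S\in\mathcal A$ and $f_i(x)=f_i(y)$ for all $i\in\bar S$. For a system $\sigma\supseteq R$, define

$$
\mathrm{Close}_j(\sigma)=\text{the least system containing $R$ and all facts of $\sigma$ at cuts that contain $j$.}
$$

Since $\sigma$ is one such system, $\mathrm{Close}_j(\sigma)$ is a $j$-refinement of $\sigma$.

Start from $\top$ and apply $\mathrm{Close}_1,\dots,\mathrm{Close}_n$ cyclically until a whole cycle changes nothing. Call the result $\sigma^*$. It contains $R$ and satisfies $\mathrm{Close}_j(\sigma^*)=\sigma^*$ for every $j$.

**Theorem 4.3 (Soundness).** *Let $x\approx_Sy$ be in $\sigma^*$. In every private protocol, the views of $\bar S$ on $x$ and $y$ have the same distribution. In a $\delta$-private protocol with $r$ steps, they are within total variation distance $C^r\sqrt{2\delta}$, where $C\geq 1$ depends only on $f$ and $\mathcal A$.*

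**Theorem 4.4 (Realization).** *If a system is realized by a finite protocol, then so is each of its $j$-refinements.*

**Theorem 4.5 (Characterization).** *The following are equivalent.*

1. *Some private protocol, of any length, computes $f$ with error less than $1/2$.*
2. *For every party $i$, each fact $x\approx_{N\setminus\{i\}}y$ in $\sigma^*$ satisfies $f_i(x)=f_i(y)$.*
3. *Some finite private protocol computes $f$ with error zero.*

*Condition 2 is decidable in time polynomial in $2^n|X|$. If it fails, every $\delta$-private protocol with error at most $1/3$ has $\Omega(\log(1/\delta))$ steps.*

The protocol that realizes $\sigma^*$ is maximally informative. If any private protocol lets a coalition distinguish two inputs even slightly, this one lets it distinguish them with certainty.

Theorem 4.3 is proved in Appendix A. Theorems 4.4 and 4.5 are proved in Appendix B.

## 5 Case Studies for Harebell

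We apply the calculus to two questions left by earlier work.

- **RQ1:** With a single receiver, is the known necessary condition sufficient?
- **RQ2:** When full privacy is impossible, can the leakage always be limited to the residual function?

Proofs are in Appendix C.

### 5.1 Functions with a Single Receiver

Suppose that only party $j$ has an output, given by $f$, and that $\mathcal A$ contains all coalitions. When $j$ has no input, these are the *aggregating functionalities* of [1]. That work gives a necessary algebraic condition, obtained from partition arguments, and a stronger sufficient condition.

**Corollary 5.1.** *The following are equivalent.*

1. *Some finite private protocol computes $f$ with error zero.*
2. *For every $\delta>0$, some $\delta$-private protocol with finitely many steps computes $f$ with error at most $1/3$.*
3. *For every cut $S\not\ni j$ and all $x_S,y_S\in X_S$: if $f(x_S,u)=f(y_S,u)$ holds for one $u\in X_{\bar S}$, then it holds for all $u$.*

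Condition 3 is the two-party condition [7], imposed on every cut. Partition arguments are therefore complete for a single receiver, in contrast with public outputs.

### 5.2 Best Possible Privacy

Now let all parties learn $f(x)$. The *residual function* of $x_S$ is $u\mapsto f(x_S,u)$. It describes what $\bar S$ could learn by trying all of its own inputs.

Halevi et al. [14] ask for protocols that are private against minorities and reveal at most the residual function to any coalition. They construct such protocols for several classes of functions.

**Corollary 5.2.** *Every $f:X\to Y$ has a finite protocol with error zero in which*

- *the distribution of the view of any coalition $T$ with $|T|<n/2$ depends only on $x_T$ and $f(x)$, and*
- *the distribution of the view of any coalition $T$ depends only on $x_T$ and the residual function of $x_{\bar T}$.*

## 6 Related Work

**Two parties.** Kushilevitz [20] and Beaver [5] characterize privately computable functions by alternately splitting the rows and columns of their tables. Our fixed point is a multi-party counterpart of that procedure. The two-party characterization extends to statistical privacy [18, 21], and randomized two-party functions are treated in [4]. The factorization across a cut is classical, and its Hellinger form in Lemma A.2 is the cut-and-paste lemma of [3]. Our lower bound adds the bookkeeping across all cuts.

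**More than two parties.** The honest-majority theorems [8, 10] extend to families in which no two coalitions cover all parties [15]. Beyond that range there are results for Boolean outputs [12] and ternary outputs [17]. Chor and Ishai [11] exhibit the limits of partition arguments. The closest earlier work we know is [1], which treats a single receiver, and [14], which treats residual leakage. Theorem 4.5 places no restriction on the outputs or on the coalitions.

**Protocol ingredients.** Randomly permuted tables and random linear encodings appear in private simultaneous messages [13] and in non-interactive secure computation [6]. The latter obtains residual security for all functions from correlated randomness supplied by a trusted dealer. Our encoding follows that tradition. The additive masks are standard [9], and multiplying secret random group elements is familiar from [16]. The new ingredient is Lemma B.2, which generates the required correlation without a dealer and with exactly prescribed leakage to every coalition.

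**Program logics.** Bluebell [2] develops the view of relational statements as conditioning, and its interaction with independence. The factorization across a cut can be read in the same way. Conditional independence has also been used to verify probing security [19]. Both works reason about a given program, whereas our question quantifies over all protocols.

## 7 Conclusions and Future Work

Perfectly private computation of a finite deterministic function is governed by a finite fixed point. The rules behind it are elementary, and the realization theorem shows that no further rule is needed.

Three questions remain. First, we do not know whether statistical protocols with at least logarithmically many messages compute more functions than perfect ones. Second, our construction feeds the views of one protocol into the next as inputs, so its size grows extremely fast, and we do not know how much of this growth is necessary. Third, randomized functionalities and actively cheating parties are outside our results.

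## A Soundness

**Lemma A.1 (Conditioning on a cut).** *Fix a protocol with finitely many steps and a cut $S$.*

1. *The distribution of the transcript factors as $\mu_x(\tau)=\alpha(\tau,x_S)\,\beta(\tau,x_{\bar S})$.*
2. *Given $\tau$, the views of $S$ and $\bar S$ are independent. The distribution of each depends only on $\tau$ and that side's inputs.*
3. *If two executions of a finite protocol have the same transcript, then the views of $S$ in one and of $\bar S$ in the other form an execution.*

*Proof.* Fix $\tau$. Run the parties of $S$ alone, supplying their incoming messages from $\tau$. Let $E$ be the event that their outgoing messages agree with $\tau$, and define $E'$ likewise for $\bar S$.

By induction on the steps, the full run has transcript $\tau$ exactly when both events occur. In that case its views are those of the two separate runs. The event $E$ depends only on the inputs and tapes of $S$, and $E'$ only on those of $\bar S$. All three claims follow. ∎

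We use the Hellinger distance $h(P,Q)=(1-\int\sqrt{dP\,dQ})^{1/2}$. It is a metric, it does not increase under randomized maps, and it satisfies $h^2\le d_{\rm TV}\le\sqrt2\,h$. The *distance* $d_S(x,y)$ of a fact is the Hellinger distance between the views of $\bar S$ on $x$ and $y$.

**Lemma A.2 (Quantitative laws).** *In a protocol with finitely many steps, $d_S$ satisfies the triangle inequality, and $d_{S'}(x,y)\le d_S(x,y)$ for $S\subseteq S'$. If $x,y$ agree outside $S$, $x,z$ agree on $S$, and $w=(y_S,z_{\bar S})$, then*

$$
d_S(z,w)\le d_S(x,y)+2\,d_{\bar S}(x,z).
$$

*Proof.* The first two claims are the metric property and data processing.

The transcript is a function of the view of either side. Together with Lemma A.1(2), this shows that the distance of a fact at $S$ or at $\bar S$ equals the Hellinger distance between the two transcript distributions.

Lemma A.1(1) gives $\mu_x\mu_w=\mu_y\mu_z$ pointwise, and so $h(\mu_x,\mu_w)=h(\mu_y,\mu_z)$. Therefore

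$$
h(\mu_z,\mu_w)\le h(\mu_z,\mu_x)+h(\mu_y,\mu_z)\le h(\mu_x,\mu_y)+2h(\mu_x,\mu_z).\qquad∎
$$

**Proof of Theorem 4.3.** For each $j$ we have $\sigma^*=\mathrm{Close}_j(\sigma^*)$. Thus each fact of $\sigma^*$ has a finite derivation whose premises are facts of $R$ and facts of $\sigma^*$ at cuts containing $j$. Fix one such derivation for every fact and every $j$.

By Lemma A.2 there is a constant $C\ge1$ such that, in any protocol with finitely many steps, each conclusion has distance at most $C$ times the largest distance of its premises.

Take a $\delta$-private protocol. Let $D_t$ be the largest distance of a fact of $\sigma^*$ after $t$ steps, so that $D_0=0$. Facts of $R$ have distance at most $\sqrt\delta$ at all times, because partial views are functions of final views.

If step $t+1$ has receiver $j$, then distances at cuts containing $j$ do not change, because the observing coalition excludes $j$. Hence

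$$
D_{t+1}\le C\max(D_t,\sqrt\delta),
$$

and so $D_r\le C^r\sqrt\delta$. This proves the second claim.

When $\delta=0$, the two views have the same distribution after every finite number of steps. The final views then have the same distribution as well. ∎

## B Realization

We prove Theorem 4.4 by induction on the number of parties, for all finite input sets at once. For one party there are no cuts, and the statement is trivial.

Section B.1 is purely combinatorial. Sections B.2 and B.3 assume the theorem for $m$ parties. Section B.4 deduces it for $m+1$.

### B.1 Chains of Refinements

Call a pair of relations $\approx$ at $S$ and $\approx'$ at $\bar S$ *rectangular* if $x\approx y$ and $x\approx'z$ imply $z\approx w$ and $y\approx'w$, where $w=(y_S,z_{\bar S})$. Closure under frame means that $(\approx_S,\approx_{\bar S})$ is rectangular for every cut.

**Lemma B.1 (Hybrids).** *Let $\sigma'\subseteq\sigma$ be systems with relations $\approx'$ and $\approx$. Suppose that $(\approx'_S,\approx_{\bar S})$ is rectangular for every cut $S$. Then $\sigma'$ is obtained from $\sigma$ by a finite sequence of refinements.*

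*The hypothesis holds, in particular, if for every cut $S$ the two systems agree at $S$ or at $\bar S$.*

*Proof.* For a set $J$ of parties, let $\sigma_J$ use $\approx_S$ at cuts $S\supseteq J$ and $\approx'_S$ at all other cuts. It is closed under frame, because every pair of complementary relations that can occur is rectangular.

For widen, take $S\subseteq S'$. If $J\subseteq S'$, then the relation at $S'$ is $\approx_{S'}$, which contains both $\approx_S$ and $\approx'_S$. Otherwise both cuts use $\sigma'$. Thus $\sigma_J$ is a system.

Adding $j$ to $J$ only shrinks relations, and only at cuts that exclude $j$, so it is a $j$-refinement. The empty set gives $\sigma$, and the set of all parties gives $\sigma'$.

In the special case, every mixed pair is a pair of $\sigma$ or a pair of $\sigma'$. ∎

### B.2 Sampling a Group Element

**Lemma B.2 (Sampling).** *Let $M$ be a set of $m$ parties. Let $G$ be a finite group with subgroups $G_S$, for $S\subseteq M$, such that*

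- *$G_\emptyset=\{1\}$, $G_M=G$, and $G_S\subseteq G_{S'}$ whenever $S\subseteq S'$;*
- *$G_S$ and $G_{S'}$ commute elementwise whenever $S\cap S'=\emptyset$.*

*Then there are a finite protocol among $M$, without inputs, and a $G$-valued function $g$ of the tapes with the following property. For every $S\subseteq M$, conditioned on the view of $M\setminus S$, the element $g$ is uniform on a left coset of $G_S$.*

*Proof.* List the nonempty subsets of $M$ as $U_1,\dots,U_r$, and choose a leader in each. We first build a protocol whose input is $k=(k_1,\dots,k_r)\in G^r$, where the leader of $U_s$ holds $k_s$. Put

$$
g=k_1k_2\cdots k_r,\qquad h_s=k_{s+1}\cdots k_r,\qquad h_r=1.
$$

*Operations.* Consider two kinds of permutations of $G^r$, each of which changes only the coordinate $k_s$:

- a *free* operation at $s$ is $k_s\mapsto\beta k_s$, with $\beta\in G$;
- a *guided* operation at $s$ is $k_s\mapsto k_sh_s\gamma h_s^{-1}$, with $\gamma\in G_{U_s}$.

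The guided operation replaces $g$ by $g\gamma$. It replaces $h_u$ by $h_u\gamma$ for $u<s$, and leaves $h_u$ unchanged for $u\ge s$.

At *stage* $t\in\{1,\dots,r+1\}$, allow the free operations at indices $s<t$ and the guided operations at indices $s\ge t$.

We claim that allowed operations at $s<s'$ commute when $U_s\cap U_{s'}=\emptyset$. If the operation at $s$ is free, it involves only $k_s$. The other operation involves only coordinates with index at least $s'$, so the two commute.

Otherwise both are guided, say by $\gamma$ and $\gamma'$. The operation at $s$ does not affect $k_{s'}$ or $h_{s'}$. The operation at $s'$ replaces $h_s$ by $h_s\gamma'$, and

$$
(h_s\gamma')\,\gamma\,(h_s\gamma')^{-1}=h_s\gamma h_s^{-1},
$$

because $\gamma$ and $\gamma'$ commute. This proves the claim.

*Systems.* For a cut $S$ of $M$, let $H_S^t$ be the group generated by the operations allowed at stage $t$ at indices $s$ with $U_s\subseteq S$. Let $\sigma^t$ have the orbits of $H^t_S$ as its $\approx_S$-classes.

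The group $H_S^t$ changes only inputs held in $S$, and it grows with $S$. This gives widen.

For frame, let $y=\phi(k)$ and $z=\psi(k)$, with $\phi\in H_S^t$ and $\psi\in H^t_{M\setminus S}$. By the claim, $\phi(z)=\psi(y)$. This point agrees with $y$ on $S$ and with $z$ outside $S$, and it lies in the $H_S^t$-orbit of $z$. Hence $\sigma^t$ is a system.

*Realization.* In $\sigma^{r+1}$ all operations are free. Two inputs are related at $S$ exactly when they agree on every $k_s$ with $U_s\not\subseteq S$. This system is realized by having each leader send $k_s$ to the other members of $U_s$.

Passing from $\sigma^{t+1}$ to $\sigma^t$ replaces arbitrary changes of $k_t$ by guided ones. Thus $\sigma^t\subseteq\sigma^{t+1}$, and the two differ only at cuts that contain $U_t$. A cut and its complement cannot both contain $U_t$.

Lemma B.1 and Theorem 4.4 for $m$ parties now show that $\sigma^r,\dots,\sigma^1$ are all realized by finite protocols.

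*The sampler.* Let the leaders draw $k$ uniformly from their tapes and run the protocol that realizes $\sigma^1$. The cases $S=\emptyset$ and $S=M$ are immediate, so let $S$ be a cut.

The view of $M\setminus S$ determines the $\approx_S$-class of $k$. All operations at stage 1 are guided, so on this class $g$ stays in one left coset of $G_S$.

Fix $\gamma\in G_S$ and let $s$ be the index with $U_s=S$. The guided operation at $s$ by $\gamma$ preserves the uniform distribution of $k$ and preserves each class. The distribution of the view given $k$ is constant on each class. Hence the joint distribution of the view and $g$ is invariant under $g\mapsto g\gamma$. So $g$ is conditionally uniform on its coset. ∎

### B.3 Delivering Labels to a Receiver

Let the parties $i\in M$ have finite input sets $A_i$. A *labelling* consists of a function $c_S$ on $A_S=\prod_{i\in S}A_i$ for each nonempty $S\subseteq M$, subject to one condition. If $S'\subseteq S$, and $a,a'\in A_S$ agree outside $S'$ and satisfy $c_{S'}(a_{S'})=c_{S'}(a'_{S'})$, then $c_S(a)=c_S(a')$.

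**Lemma B.3 (Delivery).** *Let $M$ be a set of $m$ senders with a labelling, and let $j\notin M$ be a receiver without input. There is a finite protocol with the following properties.*

1. *The tapes and received messages of the senders are jointly independent of the inputs.*
2. *Let $\emptyset\ne S\subseteq M$, and let $a,a'$ agree outside $S$. The views of $(M\setminus S)\cup\{j\}$ on $a$ and $a'$ have the same distribution if $c_S(a_S)=c_S(a'_S)$. Otherwise they have disjoint supports.*

*Proof.* *Encoding.* Let $W$ be the vector space of functions $w:A_M\to\mathbb F_2^M$. We call $w(b)$ the row of $w$ at $b$, and write $e_i$ for the standard basis vectors of $\mathbb F_2^M$.

For $\alpha\in A_i$, let $E_i(\alpha)\in W$ have row $e_i$ at every $b$ with $b_i\ne\alpha$, and zero rows elsewhere. Put

$$
E(a)=\sum_{i\in M}E_i(a_i).
$$

Its row at $b$ indicates the coordinates where $b$ differs from $a$. In particular, its only zero row is at $a$.

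*Groups.* For nonempty $S\subseteq M$, choose

- a permutation $\pi$ of $A_S$ that preserves $c_S$, acting on $A_M$ through the coordinates in $S$; and
- a matrix $\Lambda_\beta\in GL(\mathbb F_2^S)$ for each $\beta\in A_S$, acting as the identity on the coordinates outside $S$.

These data define an invertible linear map $\gamma$ of $W$ by

$$
(\gamma w)(\pi b)=\Lambda_{b_S}\,w(b).
$$

Such maps form a group $G_S$. Set $G_\emptyset=\{1\}$. The labelling condition gives $G_{S'}\subseteq G_S$ for $S'\subseteq S$.

For disjoint sets, the permutations act on disjoint coordinates and the matrices act on disjoint blocks. Neither permutation changes the index of the other's matrices. So the two groups commute, and Lemma B.2 applies.

We need two further properties.

**(P1)** If $i\notin S$, then $G_S$ fixes every $E_i(\alpha)$. Indeed, $\pi$ preserves $b_i$ and every $\Lambda_\beta$ fixes $e_i$.

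**(P2)** If $a,a'$ agree outside $S$, then $E(a)$ and $E(a')$ lie in the same $G_S$-orbit exactly when $c_S(a_S)=c_S(a'_S)$.

To prove (P2), suppose first that $\gamma E(a)=E(a')$. Then $\pi$ maps the unique zero row $a$ to the unique zero row $a'$, so the labels agree.

Conversely, suppose the labels agree, and let $\pi$ exchange $a_S$ and $a'_S$ and fix everything else. For $\beta\in A_S$, let $u(\beta)$ and $u'(\beta)$ in $\mathbb F_2^S$ indicate where $\beta$ differs from $a_S$ and from $a'_S$. Then $u(\beta)=0$ exactly when $u'(\pi\beta)=0$.

Since $GL(\mathbb F_2^S)$ is transitive on nonzero vectors, we can choose $\Lambda_\beta$ with $\Lambda_\beta u(\beta)=u'(\pi\beta)$. Outside $S$, row $b$ of $E(a)$ already agrees with row $\pi b$ of $E(a')$. Thus $\gamma E(a)=E(a')$.

*Protocol.*

1. The senders sample $g\in G_M$ by Lemma B.2.
2. Sender $i$ now knows the coset $gG_{M\setminus\{i\}}$. By (P1), it can compute $v_i=gE_i(a_i)$.
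3. Each pair of senders shares a fresh uniform mask in $W$, drawn by one and sent to the other.
4. Sender $i$ sends to $j$ the sum of $v_i$ and all of its masks.

The masks cancel, so the messages to $j$ sum to $gE(a)$.

*Analysis.* Property 1 holds because senders receive messages only in steps 1 and 3, which do not use the inputs.

For property 2, condition on the sampler's execution and on all masks known to $M\setminus S$. The masks inside $S$ make the final messages from $S$ uniform subject to their sum. That sum is determined by $gE(a)$ and by data that $M\setminus S$ holds.

The coalition's view therefore determines, and can be generated from, three things: its own inputs, its view $V$ of the sampler, and $gE(a)$. The generating procedure does not depend on $a_S$.

The distribution of $V$ does not depend on $a$. Given $V$, the element $g$ is uniform on a coset $g_0G_S$, so $gE(a)$ is uniform on $g_0\,(G_S\cdot E(a))$. By (P2), the sets obtained for $a$ and $a'$ are equal when the labels agree and disjoint otherwise. ∎

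### B.4 Realizing a Refinement

We complete the inductive step. Let $N=M\cup\{j\}$ with $|M|=m$. Let a finite protocol $\Pi$ realize $\sigma$, and let $\sigma'$ be a $j$-refinement of $\sigma$. Write $\approx$ and $\approx'$ for their relations.

We run $\Pi$ and then the protocol of Lemma B.3, in which each sender uses its whole view of $\Pi$ as its input. Accordingly, let $A_i$ be the finite set of possible views of party $i$ in $\Pi$.

*Labels.* Let $\emptyset\ne S\subseteq M$. Call $a_S\in A_S$ *consistent* if it occurs in some execution of $\Pi$. Give every inconsistent tuple the same label $\bot$.

A consistent $a_S$ determines the inputs $x_S$ and the transcript $\tau$ across $S$. Choose an execution containing $a_S$, let $u$ be the input of $\bar S$ in it, and set

$$
c_S(a_S)=(\tau,K),\qquad K=\{y_S:(x_S,u)\approx'_S(y_S,u)\}.
$$

This does not depend on the chosen execution. Suppose another one has input $(x_S,v)$. Then the view $a_S$ is possible on both inputs. Since $\Pi$ realizes $\sigma$, we have $(x_S,u)\approx_{\bar S}(x_S,v)$.

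The cut $\bar S$ contains $j$, so this fact also belongs to $\sigma'$. The frame rule in $\sigma'$ then shows that $u$ and $v$ give the same set $K$.

*The labelling condition.* Let $S'\subseteq S$. Suppose $a,a'\in A_S$ agree outside $S'$ and have the same label on $S'$. If both are inconsistent, there is nothing to prove. By symmetry, assume that $a$ occurs in an execution with input $x$.

Then $a'_{S'}$ is consistent and has the same transcript across $S'$ as $a_{S'}$. By Lemma A.1(3), substituting it for $a_{S'}$ gives an execution containing $a'$. Let $y$ be the input of that execution.

Equality of the labels on $S'$ gives $x\approx'_{S'}y$, and widen gives $x\approx'_Sy$. The views outside $S$ have not changed, so neither has the transcript across $S$. Hence $c_S(a)=c_S(a')$.

*Cuts containing $j$.* The observing coalition consists of senders. By Lemma B.3(1), the second phase adds to its view only data independent of the first phase. Equal distributions stay equal, and disjoint supports stay disjoint. This is what is required, since $\sigma$ and $\sigma'$ agree at these cuts.

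*Cuts excluding $j$.* Let $x,y$ agree outside such a cut $S$.

Suppose $x\approx'_Sy$. Then $x\approx_Sy$, so the first-phase view $a_{\bar S}$ has the same distribution on both inputs. The label $c_S(a_S)$ consists of the transcript, which is a function of $a_{\bar S}$, and the set $K$, which is the same for $x$ and $y$.

By Lemma B.3(2), the conditional distribution of the second-phase view depends only on $a_{\bar S}$ and this label. The complete views therefore have the same distribution.

Conversely, suppose some complete view of $\bar S$ is possible on both $x$ and $y$. By Lemma B.3(2), the two corresponding labels are equal. Their sets $K$ are the $\approx'_S$-classes of $x$ and of $y$, so $x\approx'_Sy$.

The composed protocol is finite and realizes $\sigma'$. This proves Theorem 4.4. ∎

### B.5 Proof of Theorem 4.5

*(1) implies (2).* Let $x\approx_{N\setminus\{i\}}y$ be in $\sigma^*$. By Theorem 4.3, the output of party $i$ has the same distribution on $x$ and $y$. Both $f_i(x)$ and $f_i(y)$ have probability greater than $1/2$ under this distribution, so they are equal.

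*(2) implies (3).* The system $\sigma^*$ is obtained from $\top$ by finitely many refinements. By Theorem 4.4, a finite protocol realizes it. That protocol is private because $R\subseteq\sigma^*$. The view of party $i$ determines the $\approx_{N\setminus\{i\}}$-class of the input, on which $f_i$ is constant.

*(3) implies (1).* This is immediate.

*Complexity.* There are at most $2^n|X|^2$ facts, so each closure is computed in polynomial time by applying the rules until nothing new is derived. Every closure that changes the system increases the total number of equivalence classes, which is at most $2^n|X|$.

*Statistical privacy.* If (2) fails, some fact $x\approx_{N\setminus\{i\}}y$ of $\sigma^*$ has $f_i(x)\neq f_i(y)$. With error at most $1/3$, the two views of party $i$ have total variation distance at least $1/3$. Theorem 4.3 gives $C^r\sqrt{2\delta}\ge1/3$, so $r=\Omega(\log(1/\delta))$. ∎

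## C Case Studies

For $x,y$ that agree outside $S$, write $x\equiv_Sy$ if $x_S$ and $y_S$ have the same residual function. These relations satisfy widen and preserve $f$.

Both $\equiv_S$ and the relation of $\top$ at $S$ are *context-free*: among pairs that agree outside $S$, they depend only on $x_S$ and $y_S$. Any two context-free relations at complementary cuts are rectangular.

**Proof of Corollary 5.1.** Clearly (1) implies (2).

Assume (2), and let $j\notin S$ and $f(x_S,u)=f(y_S,u)$. The fact $(x_S,u)\approx_S(y_S,u)$ is in $R$. For any $v$, so is $(x_S,u)\approx_{\bar S}(x_S,v)$, because the coalition $S$ has no output.

By Lemma A.2, the fact $(x_S,v)\approx_S(y_S,v)$ has distance at most $3\sqrt\delta$, whatever the number of steps. For small $\delta$, the two views of party $j$ are thus at total variation distance less than $1/3$. This forces $f(x_S,v)=f(y_S,v)$, which is (3).

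Assume (3). Use $\equiv_S$ at cuts that exclude $j$, and the relations of $\top$ at cuts that contain $j$. This is a system and a $j$-refinement of $\top$, so a finite protocol realizes it. It contains $R$ by (3), and $f$ is constant on its classes at $N\setminus\{j\}$. This gives (1). ∎

**Proof of Corollary 5.2.** Let $\sigma_1$ use $\equiv_S$ when $|S|\le n/2$, and the relations of $\top$ otherwise. It is a system. All the relations involved are context-free, so Lemma B.1 leads from $\top$ to $\sigma_1$ by refinements.

Let $\sigma_2$ agree with $\sigma_1$ when $|S|\le n/2$. When $|S|>n/2$, let it relate $x$ and $y$ exactly when they agree outside $S$ and $f(x)=f(y)$. Widen holds because $\equiv$ preserves $f$.

For frame, only cuts with sides of unequal size need checking. Let $|S|>n/2$, $x\approx_Sy$, $x\equiv_{\bar S}z$ and $w=(y_S,z_{\bar S})$. Then $y\equiv_{\bar S}w$, and

$$
f(z)=f(x)=f(y)=f(w).
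$$

So the pair is rectangular, and $\sigma_2$ is a system.

The systems $\sigma_2\subseteq\sigma_1$ differ on at most one side of each cut. By Lemma B.1 and Theorem 4.4, a finite protocol realizes $\sigma_2$.

Every relation of $\sigma_2$ preserves $f$, so every party can output $f(x)$. Every relation contains $\equiv_S$, which gives the second guarantee. The definition at $|S|>n/2$ gives the first. ∎
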